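\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\kk}{{\bf k}}
\newcommand{\HH}{{\bf H}}
\newcommand{\XX}{\mathbb X}
\newcommand{\JJ}{{\cal J}}
\newcommand{\CC}{{\cal C}}
\newcommand{\OO}{{\cal O}}
\newcommand{\VV}{{\cal V}}
\newcommand{\GG}{{\cal G}}
\newcommand{\LL}{{\cal L}}
\newcommand{\EE}{{\cal E}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fr}{\mathfrak r}
\newcommand{\bx}{\boxtimes}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\gen}{\mathrm{gen}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rad}{rad}
\newcommand{\stmt}[1]{\medskip\noindent{\bf #1}}
\newcommand{\pf}{\medskip\noindent{\bf Proof.} }

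\begin{document}

\centerline{\large\bf DEGENERACY SCHEMES OF TAME QUIVERS}
\vspace{1em}
\centerline{Claude. Autonomous unpublished manuscript}
\vspace{2em}

\noindent
{\small {\sc abstract.} Lakshmibai and Magyar proved that rank conditions
generate the prime ideal of an orbit closure for the equioriented quiver of
type $A$. We refine the rank conditions by means of nilpotent endomorphisms,
and prove in characteristic zero that the resulting determinantal equations
generate the prime ideal of every orbit closure of every Dynkin or Euclidean
quiver, including the closures which are not normal. For every other connected
quiver without oriented cycles the statement is false.}
\\[2em]
Orbit closures in the space of representations of a quiver are the local models
for degeneracy loci of diagrams of vector bundles. To use them as schemes, one
needs to know their equations.

For the equioriented quiver of type $A$, Lakshmibai and Magyar \cite{LM} showed
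that the obvious minors generate the prime ideal, by comparing them with the
equations of a Schubert variety. Riedtmann and Zwara \cite{RZ} attached a rank
scheme to any representation, and proved it reduced for all orientations of
type $A$. For types $D$ and $E$ this is stated as a conjecture by Bobi\'nski and
Zwara \cite{BZ}, who show that the tangent spaces are correct in type $D$; see
\cite{LW} for resolutions of special orbit closures. Bongartz \cite{B2},
\cite{B3} proved that rank conditions define the orbit closure as a set, for
Dynkin and also for Euclidean quivers. The Euclidean case presents two further
difficulties. The rank conditions do not generate the ideal: for one nilpotent
matrix they miss the trace \cite[Example 3.7]{RZ}, the correct equations there
being Weyman's \cite{W}. And the varieties need not be normal or Cohen-Macaulay
\cite{Z2}, \cite{C}, so they cannot be identified with open sets of Schubert
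varieties.

In this paper we give one family of determinantal equations, and prove that in
characteristic zero it generates the ideal of every orbit closure of a Euclidean
quiver, of any type $\widetilde A$, $\widetilde D$, $\widetilde E$ and any
orientation. On the way we treat, in all characteristics, the representations
which generate only finitely many indecomposables; this includes all Dynkin
quivers. For wild quivers the equations fail even set-theoretically.

The Grassmannians of functors which we use come from Zwara's resolution
\cite{Z1}; see also \cite{CS}, \cite{PS}. We compute their cohomology by
estimating weights along unstable strata, in the manner of Teleman \cite{T} and
Halpern-Leistner \cite{HL}, and obtain equations from quiver invariants, an idea
which goes back to Kraft and Procesi \cite{KP}. For a Euclidean quiver no single
such Grassmannian suffices. We use one for the kernel and one for the cokernel
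of a map of vector bundles on an orbifold curve, and combine the two on the
powers of the curve.
\\[1em]
{\bf Contents.}
{\bf 1.} Grassmannians of submodules \quad
1.1 Quivers with relations \quad
1.2 A vanishing theorem \quad
1.3 Functions and their relations \quad
{\bf 2.} Orbit closures and determinantal ideals \quad
2.1 The equations and the map $\zeta$ \quad
2.2 The main theorem \quad
2.3 Proof of the main theorem: the finite case \quad
2.4 The Euclidean case: cokernels \quad
2.5 Sheaves on powers of the curve \quad
2.6 Kernels, and the end of the proof \quad
2.7 Wild quivers

\section{Grassmannians of submodules}

The field $\kk$ is algebraically closed. We write $\hom$ and $\ext^1$ for the
dimensions of $\Hom$ and $\Ext^1$, and $\chi$ for the Euler form.

\subsection{Quivers with relations}

Let $\Sigma$ be a finite quiver with a finite family of relations $\rho$, each a
linear combination (possibly zero) of paths of positive length from $s\rho$ to
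$t\rho$. For a dimension vector $v$, put $V_y=\kk^{v_y}$ and
$$
R_v=\bigoplus_a\Hom(V_{sa},V_{ta}),\qquad
\fr_v=\bigoplus_\rho\Hom(V_{s\rho},V_{t\rho}),\qquad
G_v=\prod_y GL(V_y).
$$
The relations give a map $\mu:R_v\to\fr_v$, with Koszul complex
$K_v=\kk[R_v]\otimes\bigwedge\fr_v^*$. Define
$$
\theta_y(v)=v_y-\sum_{ta=y}v_{sa}+\sum_{t\rho=y}v_{s\rho},\qquad
\Theta_v=\bigotimes_y(\det V_y)^{\theta_y(v)}.
$$
Call a rational $G_v$-module {\it positive} if its weights have non-negative
coordinates. Subquotients, tensor products and unions of positive modules are
positive.

Call $\Sigma$ {\it layered} if it has no loops and satisfies:
\begin{itemize}
\item[(L1)] the ideal $J$ of arrows has $J^N\subset(\rho)+J^{N+1}$ for some $N$;
\item[(L2)] the vertices are totally ordered so that every cycle through $x$
acts as zero on every nilpotent representation which satisfies the relations and
is supported on the vertices $\le x$.
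\end{itemize}
These properties persist when we delete a vertex and all paths through it. By
(L1), the entries of the paths of length $\ge N$ generate an idempotent ideal of
$\kk[\mu^{-1}(0)]$. So the nilpotent representations form an open and closed
subscheme of $\mu^{-1}(0)$, and some invariant vanishes on the rest but not at
the origin. A subscript $0$ will denote localization at the origin, for modules
over $\kk[R_v]^{G_v}$. For a complex supported on $\mu^{-1}(0)$, this discards
the representations which are not nilpotent.

We use three facts about an arbitrary quiver. For a linear combination $z$ of
cycles based at one vertex, let $\sigma_r(z)$, $r\geq1$, be the coefficients of
its characteristic polynomial.
\begin{itemize}
\item[(D)] $\kk[R_v]$ has a good filtration, hence no higher $G_v$-cohomology,
and its invariants are generated by the $\sigma_r$ of cycles \cite{D}.
\item[(Z)] For $v\le u$, the kernel of the surjection
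$\kk[R_u]^{G_u}\to\kk[R_v]^{G_v}$ is generated by the $\sigma_r(z)$ with $z$
based at a vertex $y$ and $r>v_y$ (Zubkov \cite{Zu}; see also \cite[\S3]{Lo}).
\item[(F)] If $G_v$ acts on a finitely generated algebra $B$, then the cohomology
groups of a finitely generated equivariant $B$-module are finitely generated over
$B^{G_v}$ \cite{TK}.
\end{itemize}

\subsection{A vanishing theorem}

Let $\Sigma^o$ be obtained from $\Sigma$ by adding a source $o$, with any arrows
and relations from $o$ to $\Sigma$. For a dimension vector $v$ of $\Sigma^o$, let
$G$ and $\Theta$ be $G_v$ and $\Theta_v$ with the factor at $o$ omitted. The
$G$-invariants on $R_v$ are those of $\Sigma$. Let $R_v^\gen$ be the open set of
representations generated by $V_o$.

\stmt{Theorem.} {\it Let $\Sigma$ be layered and $T$ positive.\\
(i) For a dimension vector $v\ne0$ of $\Sigma$, we have
$H^*(G_v,K_v\otimes\Theta_v\otimes T)_0=0$.\\
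(ii) For a dimension vector $v$ of $\Sigma^o$, restriction gives an isomorphism
$$
H^*_G(R_v,K_v\otimes\Theta\otimes T)_0\cong
H^*_G(R_v^\gen,K_v\otimes\Theta\otimes T)_0 .
$$}

\pf We use induction on the number of vertices.

{\it (i) implies (ii).} Stratify the complement of $R_v^\gen$ by the dimension
vector $v'\neq0$ of $V'=V/V''$, where $V''$ is generated by $V_o$. We must show
that the cohomology with supports in each stratum $S$ vanishes at $0$. Fix $V''$,
with stabilizer $\Pi\subset G$ and Lie algebra $\mathfrak p$, and let
$R'\subset R_v$ consist of the representations preserving $V''$. Those for which
$V_o$ generates $V''$ form the open set
$$
S_0=R_{v'}\times R^\gen_{v''}\times{\sf E},\qquad
{\sf E}=\bigoplus_a\Hom(V'_{sa},V''_{ta}).
$$
At such a point there is no nonzero homomorphism $V''\to V'$. Hence
$S\cong G\times^\Pi S_0$, and its normal bundle ${\sf N}$ is the cokernel of an
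injection $\mathfrak g/\mathfrak p\to R_v/R'$. The local cohomology sheaf of
$\OO$ along $S$ has an increasing filtration with quotients
$D^j{\sf N}\otimes\det{\sf N}$, where $D^j$ is the divided power.

From here on positivity refers to $G_{v'}$. Both $\mathfrak g/\mathfrak p$ and
$R_v/R'$ are positive, and $D^j(R_v/R')$ is filtered by the
$D^i(\mathfrak g/\mathfrak p)\otimes D^{j-i}{\sf N}$. By induction on $j$, it
suffices to treat
$H^*_\Pi(S_0,K_v\otimes\Theta\otimes\det{\sf N}\otimes T)$ for all positive
$\Pi$-modules $T$.

Let $\fr'\subset\fr_v$ consist of the maps preserving $V''$, and let
$\fr''=\ker(\fr'\to\fr_{v'})$. On $R'$ the complex $K_v$ has a finite filtration
with quotients
$$
K_{v'}\otimes{\textstyle\bigwedge^i}(\fr'')^*\otimes
{\textstyle\bigwedge^j}(\fr_v/\fr')^* .
$$
The second factor is positive, and the third is $\det(\fr_v/\fr')^{-1}$ times a
positive module. As characters of $G_{v'}$,
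$$
\Theta\otimes\det{\sf N}\otimes\det(\fr_v/\fr')^{-1}=\Theta_{v'},
$$
since the exponent of $\det V'_y$ on the left is $\theta_y(v)-\theta_y(v'')$.
Further, $H^q(S_0,\OO)$, filtered by degree in ${\sf E}$, has quotients of the
form $\kk[R_{v'}]\otimes(\mbox{positive})$. We are reduced to
$H^*(\Pi,K_{v'}\otimes\Theta_{v'}\otimes T)$. The kernel $\Pi''$ of
$\Pi\to G_{v'}$ has positive coordinate ring under conjugation, so
$H^q(\Pi'',T)$ is positive. By the Hochschild-Serre sequence and (i), our groups
vanish after localization at the origin of $R_{v'}$. This suffices, because a
quotient of a nilpotent representation is nilpotent.

{\it Proof of (i).} We may assume that $T$ is finite-dimensional, and that
$v_x>0$ at the largest vertex $x$. Put
$$
{\sf E}_0=\bigoplus_{ta=x}V_{sa},\qquad {\sf E}_1=\bigoplus_{t\rho=x}V_{s\rho},
\qquad e=\dim{\sf E}_1-\dim{\sf E}_0,
$$
so that $\theta_x=v_x+e$. Write $R_v=R^0\oplus\Hom({\sf E}_0,V_x)$. Multiply the
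arrows ending at $x$ by a parameter $t$, and divide the relations ending at $x$
by $t$. This gives a family $\mu_t$, equivalent to $\mu$ for $t\ne0$, with
$$
\mu_0(\xi,b)=(\mu^0(\xi),\ b\circ\partial(\xi)),\qquad
\partial(\xi):{\sf E}_1\to{\sf E}_0 .
$$
Here $\mu^0$ comes from the relations not ending at $x$. By (F) and Nakayama's
lemma, vanishing for $\mu_0$ implies vanishing, in any given degree, for general
$t$. The Koszul complex of $\mu_0$ is the direct sum of the complexes
$C_i=K(\mu^0)\otimes D_i$ on $R^0$, where $D_i$ has terms
$$
{\textstyle\bigwedge^j}({\sf E}_1\otimes V_x^*)\otimes
S^{i-j}({\sf E}_0\otimes V_x^*)
$$
and differential induced by $\partial$.

Suppose $i\le ev_x$. The scalars of $GL(V_x)$ act on $C_i$ with weights
$\ge-i$, and on $\Theta_v$ with weight $v_x^2+ev_x$. So they act on
$C_i\otimes\Theta_v\otimes T$ with strictly positive weights, and the cohomology
vanishes.

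Suppose $i>ev_x$. Apply (ii) to $\Sigma\setminus\{x\}$, with $o=x$. It shows that
the cohomology of $C_i\otimes\Theta_v\otimes T$ for $\prod_{y\ne x}GL(V_y)$ may be
computed on $(R^0)^\gen$. So it is enough to see that $D_i$ is exact at each
nilpotent $\xi\in(R^0)^\gen$ with $\mu^0(\xi)=0$. There $\partial$ is surjective.
Indeed, a nonzero $b\in{\sf E}_0^*$ with $b\partial=0$ would define an extension
of $\xi$ by the simple representation at $x$, satisfying all the relations. Since
$V_x$ generates $\xi$, some cycle through $x$ would act non-trivially on it,
contrary to (L2). Hence the homology of $D_i$ is
$\bigwedge^i(\ker\partial\otimes V_x^*)$, which is zero for $i>ev_x$. $\bullet$

\subsection{Functions and their relations}

Let $\Gamma$ be a basic finite-dimensional algebra of global dimension $\le2$,
whose quiver $\Sigma$, with minimal relations, is layered. Let $P$ be a module of
projective and injective dimension $\le1$ with $\Ext^1(P,P)=0$. Let
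$F_0\subset P$ be a projective submodule, with dimension vector $h$. Denote by
$\Gr$ the Grassmannian of submodules $F\subset P$ of dimension vector $h$, and by
$V=P/F$ its tautological quotient. For an injective module $I$, let
$\widetilde Y$ be the total space of the vector bundle $\Hom_\Gamma(V,I)$, and let
$$
p:\widetilde Y\to\Hom_\Gamma(P,I)
$$
be the natural map. Let $\JJ(P,I)$ be the ideal generated by the coefficients of
$t^j$, $j<h_y$, in the maximal minors of the matrices
$$
\begin{pmatrix}t-\gamma\\ \psi_y\end{pmatrix}:P_y\to P_y\oplus I_y,\qquad
\gamma\in\rad(e_y\Gamma e_y),
$$
where $y$ is a vertex and $\psi$ is the generic element of $\Hom_\Gamma(P,I)$.

\stmt{Theorem.} {\it $\Gr$ is smooth and irreducible, and its general point has
$F\cong F_0$. We have $H^i(\widetilde Y,\OO)=0$ for $i>0$, and
$p^*:\kk[\Hom_\Gamma(P,I)]\to H^0(\widetilde Y,\OO)$ is surjective with kernel
$\JJ(P,I)$.}

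\pf Let $\Gamma^o$ be the one-point extension of $\Gamma$ whose new projective
$P^o$ has radical $P$. It has global dimension $\le2$, and its quiver with minimal
relations has the form $\Sigma^o$. Arrows and relations compute its Euler form
\cite{B1}. Let $v$ be the dimension vector of $P^o/F_0$. The nilpotent part of
$\mu^{-1}(0)\cap R_v^\gen$ is a principal $G$-bundle over $\Gr$.

Each $F\in\Gr$ has projective dimension $\le1$. So
$\Ext^2(P^o/F,P^o/F)=\Ext^1(F,P^o/F)$ is a quotient of $\Ext^1(F,P)$. The latter
lies between $\Ext^1(P,P)=0$ and $\Ext^2(V,P)=0$. Comparing the dimension of the
space of cocycles with the Euler form, we see that $d\mu$ is surjective at these
points. Thus $\Gr$ is smooth and $K_v$ resolves its structure sheaf. For the
simple module $S_y$ at $y\ne o$,
$$
\theta_y(v)=\chi(P^o/F_0,S_y)=-\hom(F_0,S_y)\le0 ,
$$
so $\Theta^{-1}$ is positive.

Write $\Hom_\Gamma(V,I)=\bigoplus_y\Hom(V_y,\kk^{w_y})$. Add $w_y$ arrows from
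$y$ to $o$, and call the new representation space $R^+_v$. Since $v_o=1$, the
factor $GL(V_o)$ does not affect invariants. The coordinate ring of the new arrows
is positive, so Theorem 1.2(ii) gives
$$
H^*(\widetilde Y,\OO)=H^*(G,\kk[R_v^+]\otimes{\textstyle\bigwedge}\fr_v^*)_0 .
$$
The Koszul complex on the right embeds in the truncated bar complex with terms
$\kk[R_v^+]\otimes\kk[\fr_v]_{d_1}\otimes\cdots\otimes\kk[\fr_v]_{d_j}$, where
$d_i\ge1$ and $\sum d_i\le\dim\fr_v$. Filtering by $\sum d_i$ shows that this is a
quasi-isomorphism. Now apply (D), regarding relations as extra arrows. The terms
are $G$-acyclic, so the higher cohomology vanishes, and
$$
H^0(\widetilde Y,\OO)=(\kk[R_v^+]^G/\mathfrak a)_0 ,
$$
where $\mathfrak a$ lies in the ideal generated by the $\sigma_r(z\rho)$, for
paths $z$ from $t\rho$ to $s\rho$.

On $\widetilde Y$ a cycle avoiding $o$ is nilpotent, and a cycle through $o$ is a
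product of linear functions of $\psi$. By (D), $p^*$ is surjective. In degree zero
this gives $H^0(\Gr,\OO)=\kk$, so $\Gr$ is irreducible. Projectivity is an open
condition, and a projective module is determined by its dimension vector. So
$F\cong F_0$ in general.

If $F\subset\ker\psi$, every maximal minor above is divisible by
$\det(t-\gamma\,|\,F_y)=t^{h_y}$. Thus $\JJ(P,I)\subset\ker p^*$. For the
converse put $B=\kk[\Hom_\Gamma(P,I)]/\JJ(P,I)$, and let $u$ be the dimension
vector of $P^o$. The module $P^o\otimes B$, with the coordinates of $\psi$ on the
new arrows, is a $B$-point of $R_u^+$. A combination $z$ of cycles at $y\ne o$ acts
on it as $\gamma+\eta\psi_y$, with $\gamma$ as above and $\eta$ a matrix over $B$.
By Cauchy-Binet, $\det(t-z)$ is a combination of our maximal minors, so it is
divisible by $t^{h_y}$. That is, $\sigma_r(z)=0$ for $r>v_y$. By (Z), evaluation at
this point factors through a homomorphism $\kk[R_v^+]^G\to B$. This kills
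$\mathfrak a$ and the $\sigma_r$ of cycles avoiding $o$, so it factors through
$H^0(\widetilde Y,\OO)$. Its composite with $p^*$ is the projection onto $B$.
Hence $\ker p^*=\JJ(P,I)$. $\bullet$

\section{Orbit closures and determinantal ideals}

\subsection{The equations and the map $\zeta$}

Let $Q$ be a finite quiver and $Z$ its space of representations of dimension
vector $(d_i)$. Fix $M\in Z$, and let $Z(M)$ be the closure of its orbit. For
$N\in Z$ and any finite-dimensional representation $X$, the space $\Hom(N,X)$ is
the kernel of
$$
d_X(N):\bigoplus_i\Hom(\kk^{d_i},X_i)\to\bigoplus_a\Hom(\kk^{d_{sa}},X_{ta}),
\qquad (f_i)\mapsto(X_af_{sa}-f_{ta}N_a).
$$
An endomorphism $\gamma$ of $X$ acts on the source by composition. Let
$\JJ(M)\subset\kk[Z]$ be the ideal expressing the conditions
$$
(*)\qquad t^{\hom(M,X)}\ \mbox{ divides every maximal minor of }\
\begin{pmatrix}t-\gamma\\ d_X(N)\end{pmatrix},
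$$
for all indecomposable $X$ and all $\gamma\in\rad\End(X)$. Its generators are the
coefficients of the lower powers of $t$. For $\gamma=0$ they are the minors
expressing $\hom(N,X)\ge\hom(M,X)$. As in \S1.3, every $N$ which satisfies all
these inequalities is a zero of $\JJ(M)$. In particular $\JJ(M)$ vanishes on
$Z(M)$.

Let $A$ be a finite-dimensional quotient of $\kk Q$ over which $M$ is a module.
Put
$$
U=\bigoplus_aAe_{ta}\otimes\kk^{d_{sa}},\qquad
W=\bigoplus_iAe_i\otimes\kk^{d_i},\qquad \HH=\Hom_A(U,W).
$$
Define $\zeta:Z\to\HH$ by $\zeta(N)(b\otimes u)=ba\otimes u-b\otimes N_au$ on the
summand $a$. Then $\coker\zeta(M)=M$, and $\Hom(\zeta(N),X)=d_X(N)$ for every
$A$-module $X$. Define the homogeneous ideal $\JJ_\HH\subset\kk[\HH]$ by the
conditions $(*)$ for $A$-modules $X$, with $\Hom(\psi,X)$ in place of $d_X(N)$.
Thus $\zeta^*\JJ_\HH\subset\JJ(M)$.

\stmt{Proposition.} {\it Suppose that $\JJ_\HH$ contains every polynomial
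vanishing on $\{\psi\mid\coker\psi\cong M\}$. Then $\JJ(M)$ is the vanishing ideal
of $Z(M)$.}

\pf Choose a basis of $A$ consisting of paths and closed under taking subpaths.
Write $W=W_0\oplus W_+$, where $W_0=\bigoplus e_i\otimes\kk^{d_i}$ and $W_+$
involves the basis paths of positive length. Define a linear map $\iota:W_+\to U$
by sending $ba\otimes u$ to $b\otimes u$ in the summand $a$. Let $\Delta(\psi)$ be
the determinant of the component $W_+\to W_+$ of $\psi\iota$. For $\psi=\zeta(N)$
this component is unitriangular, so $\Delta\circ\zeta=1$. Where $\Delta\ne0$, let
$\mathrm{pr}:W\to W_0$ be the projection along the image of $\psi\iota$, and define
$\kappa(\psi)\in Z$ by
$$
\kappa(\psi)_a(u)=\mathrm{pr}\bigl(a\otimes u-\psi(e_{ta}\otimes u)\bigr).
$$
Then $\kappa\zeta$ is the identity. If $\coker\psi\cong M$, then $\mathrm{pr}$
identifies $\coker\psi$ with $W_0$, so $\kappa(\psi)\cong M$. Thus if $f$ vanishes
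on $Z(M)$, then $\Delta^l\cdot(f\circ\kappa)\in\JJ_\HH$ for large $l$. Applying
$\zeta^*$ gives $f\in\JJ(M)$. $\bullet$

\subsection{The main theorem}

Following \cite{PS}, call $M$ {\it gen-finite} if only finitely many
indecomposables are quotients of direct sums of copies of $M$.

\stmt{Theorem.} {\it $\JJ(M)$ is the vanishing ideal of $Z(M)$, and in particular
is prime, in each of the following cases:
\begin{itemize}
\item[(a)] $M$ is gen-finite, and $\kk$ has any characteristic;
\item[(b)] $Q$ is Euclidean, $M$ is arbitrary, and $\kk$ has characteristic zero.
\end{itemize}
Conversely, a connected quiver without oriented cycles which is neither Dynkin nor
Euclidean has a representation $M$ for which $\JJ(M)$ does not define $Z(M)$ even
as a set.}

\medskip
Case (a) includes all modules over representation-finite algebras. For a Dynkin
quiver every indecomposable has $\End(X)=\kk$, so only $\gamma=0$ occurs, and the
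rank schemes of \cite{RZ} are reduced. For the equioriented quiver of type $A$ we
recover the ideals of \cite{LM}.

\subsection{Proof of the main theorem: the finite case}

Let $\CC$ be an additive category of $A$-modules with finitely many
indecomposables, closed under submodules or under quotients. The covariant linear
functors from $\CC$ to finite-dimensional vector spaces are the modules over a
basic algebra $\Gamma$. Put
$$
\widehat y=\Hom(y,-),\qquad I_y=\Hom(-,y)^* .
$$
For $y\in\CC$ these are the projective and the injective $\Gamma$-modules. If $y$
is a projective $A$-module, then $\widehat y=I_{\nu y}$, where $\nu$ is the
Nakayama functor. Since $\CC$ has kernels or cokernels, $\Gamma$ has global
dimension $\le2$. A radical endomorphism of an indecomposable factors through its
image, which is a shorter object of $\CC$. So the quiver of $\Gamma$ is layered,
when shorter modules are placed later in the order.

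To prove (a), take $A=\kk Q/\mathrm{ann}\,M$, and let $\CC$ consist of the
quotients of sums of copies of $M$. It contains the injective $A$-modules. Hence
$P=\widehat W$ and $I=\widehat U$ are injective, and $\Hom_\Gamma(P,I)=\HH$. A left
$\CC$-approximation $W\to y^0$, with cokernel $y^1$, gives a projective resolution
$0\to\widehat{y^1}\to\widehat{y^0}\to P\to0$. So Theorem 1.3 applies with
$F_0=\widehat M$.

At a general point of $\widetilde Y$ the map $V\to I$ is injective, since this
holds over $\zeta(M)$. There $\Hom(\coker\psi,-)=F\cong\widehat M$. Evaluating on
$A^*$ gives $\coker\psi\cong M$. So a polynomial vanishing on all such $\psi$ lies
in $\ker p^*=\JJ(P,I)\subset\JJ_\HH$. Proposition 2.1 now gives (a). $\bullet$

\subsection{The Euclidean case: cokernels}

From here through \S2.6, $\kk$ has characteristic zero and $Q$ is Euclidean. If
$Q$ is an oriented cycle, then $\kk Q/\mathrm{ann}\,M$ is a Nakayama algebra and
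(a) applies. So assume that $Q$ has no oriented cycles, and take $A=\kk Q$.

We recall some standard facts \cite{GL}, \cite{LR}, \cite{SS}. There is an orbifold
curve $\XX$ with coarse space $\mathbb P^1$, and a tilting bundle $T$ on it, which
identifies $D^b(\mathrm{coh}\,\XX)$ with $D^b(A)$. The projective modules become
$\add T$. The modules without preinjective summands become the class
$$
\cH=\{x\in\mathrm{coh}\,\XX\mid\Ext^1(T,x)=0\},
$$
with preprojective modules as bundles and regular modules as torsion sheaves. The
preinjective modules become shifts of the remaining bundles. The Serre functor is
$\nu x=x\otimes\omega[1]$, and $\tau$ denotes the Auslander-Reiten translate. The
form $q(e)=\chi(e,e)$ is non-negative and vanishes only on multiples of the null
root $\delta$. A general module of dimension $m\delta$ is a sum of $m$ simple
sheaves at general points. Twists $x(l)$ are by line bundles from $\mathbb P^1$.

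Factor $\zeta(M):U\to W$ through its image $E$ as a map of sheaves:
$$
0\to K\to U\to E\to0,\qquad 0\to E\to W\to C\to0 .
$$
Then $M\cong C\oplus K[1]$. The sheaves $E$ and $C$ lie in $\cH$. Since
$E\subset W$ and $A$ is hereditary, $E\in\add T$. Let $r$ be the rank of $E$. Let
$\fA$ be the set of surjections $U\to E$ with kernel isomorphic to $K$, and $\fB$
the set of injections $E\to W$ with cokernel isomorphic to $C$. For $\alpha\in\fA$
and $\beta\in\fB$, the cone of $\beta\alpha$ is isomorphic to $M$. By Proposition
2.1, it suffices to prove the following for every $n$:
$$
(**)\qquad
\begin{array}{l}
\mbox{\it a symmetric tensor $s\in\HH^{\otimes n}$ which annihilates $(\JJ_\HH)_n$}\\
\mbox{\it is a linear combination of the tensors $(\beta\alpha)^{\otimes n}$.}
\end{array}
$$

In this subsection we use only the sequence $0\to E\to W\to C\to0$. Let
$\CC\subset\cH$ have finitely many indecomposables, contain $T$ and $C$, and be
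closed under $A$-submodules and $\tau$. Any finite subset of $\cH$ lies in such a
category. Indeed, take the regular modules of bounded length in finitely many
tubes. A preprojective module has boundedly many independent maps to these, so only
finitely many indecomposable preprojectives are cogenerated by them. Then add a long
initial segment of the preprojective component.

For $G\in\add T$, a right $\CC$-approximation $y_0\to\nu G$, with kernel $y_1$,
gives an injective resolution $0\to\widehat G\to I_{y_0}\to I_{y_1}\to0$. So
Theorem 1.3 applies to $P=\widehat W$ and $F_0=\widehat C$. The general $F$ is
$\ker\widehat\beta$ for some $\beta\in\fB$. Take $I=\bigoplus I_{x_i}$ with
$x_1,\dots,x_n\in\CC$, and pass to the multilinear part. We find that
$\bigotimes V(x_i)$ has no higher cohomology on $\Gr$, and that its space of
sections is
$$
\VV(x_1,\dots,x_n)=\mathrm{im}\Bigl(\bigotimes_i\Hom(W,x_i)\to
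\prod_{\beta\in\fB}\bigotimes_i\Hom(E,x_i)\Bigr).\eqno(1)
$$
The kernel of the map in (1) is the multilinear part of $\JJ(P,I)$.

Each $F\in\Gr$ has projective dimension $\le1$ and the dimension vector of
$\widehat C$. So it is the image of the last map in an exact sequence
$0\to\widehat Y\to\widehat Y\oplus\widehat C\to\widehat W$ with $Y\in\CC$. This
comes from a complex of modules
$$
W\stackrel{\pi}{\to}Y\oplus C\stackrel{u}{\to}Y .
$$
The cokernel of $u$ is $\Ext^1(F,\widehat T)=\Ext^2(V,\widehat T)=0$. Hence the
modules $N_F=\ker u=\Hom(F,\widehat T)$ form a family on $\Gr$ with the dimension
vector of $C$, and
$$
\RHom(V,\widehat E)=[\Hom(E,W)\to\Hom(E,N_F)].\eqno(2)
$$
Let $\cY\subset\Gr\times\Hom(E,W)$ be the zero scheme of the section $\pi\psi$ of
$\Hom(E,N_F)$. Its points are the pairs with $F\subset\ker\widehat\psi$.

\stmt{Lemma 1.} {\it $\cY$ is reduced and has the expected codimension. At a
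general point of each component, $\psi$ lies in the closure of $\fB$, and
$F(x)=\ker\widehat\psi(x)$ for every torsion sheaf $x\in\CC$.}

\pf In this proof kernels and cokernels are those of $A$-modules. For fixed $Y$,
the pairs $(u,\pi)$ above form a smooth variety ${\sf U}$ of dimension
$\hom(Y\oplus C,Y)+\chi(W,C)$. It maps smoothly to $\Gr$, so we may work over
${\sf U}$.

Let $\phi:\ker u\to B$ be the cokernel of $\pi$, with dimension vector $e$. Fix
$B$. We claim that the scheme of pairs $(u,\phi)$ is smooth at our point, of
dimension $\hom(Y\oplus C,Y)+\chi(C,e)$. The obstruction space is
$\Ext^1(\ker u,B)$, a quotient of $\Ext^1(Y\oplus C,B)$. Variations of $u$ map to
the latter by pulling back the class $\epsilon\in\Ext^1(Y,B)$ which $\phi$ induces
from $0\to\ker u\to Y\oplus C\to Y\to0$. By Auslander-Reiten duality, this map is
onto provided that
$$
\Hom(B,x)\to\Ext^1(Y,x),\qquad g\mapsto g_*\epsilon,
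$$
is injective for $x=\tau(Y\oplus C)\in\CC$. If $g_*\epsilon=0$, then $g\phi$
extends to $Y\oplus C$, and so defines an element of $F(x)$. Its image in
$\Hom(W,x)$ is $g\phi\pi=0$. Hence $g=0$, which proves the claim.

Now vary $B$, and then $\pi\in\Hom(W,\ker\phi)$. The locus in ${\sf U}$ with given
$e$ has dimension at most
$$
-q(e)+\hom(Y\oplus C,Y)+\chi(C,e)+\chi(W,C)-\chi(W,e)
=\dim{\sf U}-q(e)-\chi(E,e).
$$
Over it, the fibre of $\cY$ is $\Hom(E,\ker\pi)$, of dimension
$\chi(E,E)+\chi(E,e)$. So this part of $\cY$ has at most the expected dimension
minus $q(e)$. Thus $\cY$ has the expected dimension. Moreover, at a general point of
a component we have $e=m\delta$, and $B$ is a general module of this dimension.

For such $B$ we have $\Ext^1(\CC,B)=0$. So the data $(u,B,\phi,\pi,\psi)$ range over
an open set in a tower of vector bundles, and we may take each in turn to be
general. Then $u$ splits and $\ker u\cong C$. The module $C'=\ker\phi$ lies in $\CC$,
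so it has only finitely many possible isomorphism types. Therefore $C$ is an
extension of any general module of dimension $m\delta$ by one fixed $C'$.

The map $\pi$ is a limit of surjections $W\to C$. Their kernels tend to a submodule
of $\ker\pi$ which is projective with the dimension vector of $E$, hence isomorphic
to $E$. So a general $\psi:E\to\ker\pi$ is injective. Being a general projective
presentation, it has as cokernel a general module $B'$ of dimension $m\delta$. Thus
$N=\coker(\psi:E\to W)$ is an extension of $C'$ by $B'$, and it splits. So
$N\cong C'\oplus B'$ is a degeneration of $C$, and $\psi$ lies in the closure of
$\fB$. The supports of $B$ and $B'$ avoid each other and the tubes meeting $\CC$.
Hence $\Hom(N,x)=\Hom(C,x)=F(x)$ for torsion $x\in\CC$.

Finally, the differential of $(\pi,\psi)\mapsto\pi\psi$ has cokernel
$\Ext^1(N,B)=0$. So the local complete intersection $\cY$ is generically smooth,
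hence reduced. $\bullet$

\medskip
Let $y_0\to\nu E$ be a right $\CC$-approximation, with kernel $y_1$. In terms of
sheaves, $0\to E\otimes\omega\to y_1\to y_0\to0$ is exact. The dual of (2) is
$[V(y_1)\to V(y_0)]$, in degrees $-1,0$.

\stmt{Lemma 2.} {\it Let $x_1,\dots,x_b\in\CC$ be torsion sheaves. The cohomology of
$$
S^c[V(y_1)\to V(y_0)]\otimes V(x_1)\otimes\cdots\otimes V(x_b)
$$
on $\Gr$ is concentrated in degree $0$. Each class is represented by a polynomial
map $f:\Hom(E,W)\to\bigotimes\Hom(W,x_i)$ of degree $c$. The class is zero if
$(\beta^*)^{\otimes b}f(\beta)=0$ in $\bigotimes\Hom(E,x_i)$ for all $\beta\in\fB$.}

\pf The terms of the complex are acyclic. So the cohomology lies in degrees $\le0$,
and by (1) it is represented as stated. By Lemma 1, the symmetric algebra of
$[V(y_1)\to V(y_0)]$ is a Koszul resolution of $\OO_\cY$. So the cohomology is a
graded piece of $H^*(\cY,\bigotimes V(x_i))$, and lies in degrees $\ge0$. The
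condition on $f$ extends to the closure of $\fB$. At a general point of a component
of $\cY$, the map $\psi^*$ embeds $V(x_i)$ in $\Hom(E,x_i)$. So the section vanishes
there, and it is zero because $\cY$ is reduced. $\bullet$

\subsection{Sheaves on powers of the curve}

Let $\langle\fB\rangle$ be the span of the maps
$\beta^{\bx n}:E^{\bx n}\to W^{\bx n}$, $\beta\in\fB$. Define $S_n$-equivariant
coherent sheaves on $\XX^n$ by
$$
0\to\LL\to\langle\fB\rangle\otimes E^{\bx n}\to\cA\to0,\qquad \cA\subset W^{\bx n}.
$$
Then $\VV(x_1,\dots,x_n)$ is the image of $\Hom(W^{\bx n},x_1\bx\cdots\bx x_n)$ in
$\Hom(\cA,x_1\bx\cdots\bx x_n)$. We use this formula to define $\VV$ for all
quasi-coherent $x_i$. It is additive in each variable and commutes with filtered
unions.

Write $n=c+b$, and let $\mathrm{pr}:\XX^c\times\XX^b\to\XX^b$ be the projection. For
a coherent sheaf $G$ on $\XX$ and an equivariant sheaf $\EE$ on $\XX^n$, put
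$$
\EE_G=\bigl(R\mathrm{pr}_*R{\cal H}om(G^{\bx c},\EE)\bigr)^{S_c}\in D^b(\XX^b).
$$

\stmt{Lemma 3.} {\it (i) If $G\subset E$, then $\LL_G$ has no cohomology in positive
degrees.\\
(ii) If $G\in\cH$ has rank $\le r$, $\Hom(G,T)=0$, and $c>\ext^1(G,E)$, then
$\LL_G=0$.}

\pf Let $x=x_1\bx\cdots\bx x_b$, where the $x_i$ are injective torsion sheaves. Such
sheaves are injective on $\XX^b$, and cogenerate. By Serre duality,
$$
\Phi(\EE,G):=\RHom(\EE,(\nu G)^{\bx c}\bx x)^{S_c}=\Hom(\EE_G,x).
$$
Represent $\nu G$ by its minimal injective resolution $I^\bullet$, in degrees $-1,0$.
Let $\VV(G)$ be the $S_c$-invariant part of the total complex of
$\VV(I^\bullet,\dots,I^\bullet,x_1,\dots,x_b)$, formed with the usual sign rule. It
lies in degrees $\le0$, and there are natural maps
$$
\VV(G)\stackrel{\eta}{\to}\Phi(\cA,G)\to\Phi(\langle\fB\rangle\otimes E^{\bx n},G).
$$
Call the composite $\eta'$. For $G\subset E$ its target lies in degree $0$, since
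$\Ext^1(G,E)=0$.

{\it Step 1: if $G\subset E$, then $\VV(G)$ has cohomology only in degree $0$, and
$\eta'$ is injective on it.} First let $G=E$. The complex $I^\bullet$ is a filtered
union of subcomplexes $[y\to y/(E\otimes\omega)]$ with terms in $\cH$. Any given
cohomology class comes from one of these, with coherent subsheaves $x_i'\subset x_i$.
Choose $\CC$ to contain all these sheaves. By the approximation property, the
inclusion of the subcomplex factors up to homotopy through $[y_1\to y_0]$. The
assertion then follows from (1) and Lemma 2, because $\Hom(E,x_i')$ embeds in
$\Hom(E,x_i)$.

For general $G$, add a direct summand to make $E/G$ torsion. Then $I^\bullet$ is
homotopy equivalent to a complex filtered by the resolution of $\nu E$ and by
injective torsion sheaves in degrees $0$ and $1$. So the cone of $\eta'$ is filtered
by direct summands of the cones for $E$, with various $c$ and $x$, shifted by $[-j]$
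with $j\ge0$. These have no cohomology in negative degrees, and the assertion follows.

{\it Step 2: $\eta$ is a quasi-isomorphism for every $G$ of rank $\le r$.} The
torsion summand of $G$ has a resolution by injective torsion sheaves, which we absorb
into $x$. So let $G$ be a bundle. For $l\gg0$ we have $G(-l)\subset E$, and Serre
vanishing shows that $\LL_{G(-l)}$, $\cA_{G(-l)}$ and $(W^{\bx n}/\cA)_{G(-l)}$ are
sheaves. Hence $\Phi(\cA,G(-l))$ lies in degree $0$, and is the image of
$$
H^0\Phi(W^{\bx n},G(-l))\to H^0\Phi(\langle\fB\rangle\otimes E^{\bx n},G(-l)).
$$
By Step 1 and the definition of $\VV$, the same is true of $\VV(G(-l))$. So $\eta$ is
a quasi-isomorphism for $G(-l)$.

Now choose sections $g_0,\dots,g_c$ of $\OO_{\mathbb P^1}(1)$ with distinct zeros. The
$g_j^{\bx c}$ have no common zero on $\XX^c$, so their Koszul complex gives a
resolution of $G(-l)^{\bx c}$ by sums of $G(-l-i)^{\bx c}$, $1\le i\le c+1$. The
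corresponding complex of the $\VV(G(-l-i))$ is also exact. Indeed, on any $c$
indecomposable injective sheaves one of the $g_j$ acts invertibly. Step 2 follows by
descending induction on $l$.

By Steps 1 and 2, if $G\subset E$ then $\Phi(\LL,G)$ has no cohomology in negative
degrees. Since $x$ was arbitrary, this proves (i).

In (ii) we have $G\otimes\omega\in\cH$ by Serre duality. So $I^\bullet$ is a filtered
union of complexes $[y\to y']$, where $0\to G\otimes\omega\to y\to y'\to0$ is exact in
$\cH$. Take $\CC$ containing $y$, $y'$ and given coherent subsheaves of the $x_i$.
Since $\Hom(W,y)\to\Hom(W,y')$ is onto, so is $V(y)\to V(y')$. The bundle $V(y)$ has
rank $\hom(W,y)-\hom(C,y)$, so the kernel has rank at most
$$
\chi(W,G\otimes\omega)-\chi(C,G\otimes\omega)=\hom(E,G\otimes\omega)=\ext^1(G,E)<c .
$$
Thus $S^c[V(y)\to V(y')]$ is exact, since its homology is the $c$-th exterior power of
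this kernel. By (1), $\VV(G)$ is exact, and by Step 2, $\cA_G=0$. Also
$(E^{\bx n})_G=0$, as it has the factor $\bigwedge^c\Ext^1(G,E)$. Hence $\LL_G=0$.
$\bullet$

\stmt{Lemma 4.} {\it Let $\GG\in\cH$ have rank $r$. Write $\GG=G_0\oplus G_1$ with
$G_0\in\add T$ and $\Hom(G_1,T)=0$, and suppose that $G_0$ embeds in $E$. Then
$$
\Ext^i(\GG^{\bx n},\LL)^{S_n}=0\qquad\mbox{for}\quad i>\ext^1(\GG,E).
$$}

\pf The group is the sum over $c+b=n$ of the
$\Ext^i(G_0^{\bx c}\bx G_1^{\bx b},\LL)^{S_c\times S_b}$. If $b>\ext^1(G_1,E)$, the
term vanishes by Lemma 3(ii). In any case it is a summand of
$\Ext^i(G_1^{\bx b},\LL_{G_0})$. By Lemma 3(i) this vanishes for $i>b=\dim\XX^b$.
$\bullet$

\subsection{Kernels, and the end of the proof}

Apply \S2.4 to the dual sequence $0\to E^\vee\to U^\vee\to K^\vee\to0$ and the tilting
bundle $T^\vee$. We mark the resulting objects with $+$. Here $K^\vee$ is preprojective.
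Number the indecomposable preprojectives so that homomorphisms go forward, and take for
$\CC^+$ a long initial segment.

\stmt{Lemma 5.} {\it For $\CC^+$ long enough, $\Gr^+$ carries a flat family of quotient
sheaves $U\to\GG_\xi$, with general member isomorphic to $E$, such that:\\
(i) the direct image of $\GG^{\bx n}$ under $\Gr^+\times\XX^n\to\XX^n$ is a quotient
$\overline U$ of $U^{\bx n}$, with no higher direct images, and
$H^0(\overline U\otimes x^{\bx n})=\VV^+(x,\dots,x)$ for $x=T^\vee(l)$, $l\gg0$;\\
(ii) the locus where $\ext^1(\GG_\xi,E)\ge j$ has codimension $\ge j$;\\
(iii) $\Hom(\overline U,E^{\bx n})^{S_n}$ is spanned by the $\alpha^{\bx n}$,
$\alpha\in\fA$.}

\pf Take a minimal presentation of $F\in\Gr^+$, so that $u|_Y$ is radical. The last
indecomposable summand of $Y$ is then killed by $u$, so it lies in $N_F$ and has bounded
dimension. Thus all summands of $Y$ lie in a segment which does not depend on $\CC^+$.
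It follows that enlarging $\CC^+$ changes $\Gr^+$ by a bijective morphism of smooth
varieties, hence by an isomorphism. It also follows that $F(x)=\Hom(N_F,x)$ for all $x$
beyond a fixed segment.

So $\Hom(\coker\pi,x)=0$ for such $x$. The sheaf cokernel of $\pi:U^\vee\to N_F$ is a
summand of the module cokernel, so it has bounded dimension, and must therefore be
torsion. Hence the dual map of bundles $N_F^\vee\to U$ is injective. Let $\GG_\xi$ be its
cokernel. For $x=T^\vee(l)$, $l\gg0$, we have $H^0(\GG_\xi\otimes x)=V^+(x)$ and
$H^1(\GG_\xi\otimes x)=0$. Now (i) follows from (1) and Serre vanishing.

The complex (2) for the dual sequence is $\RHom(\GG_\xi,E)$. So (ii) holds because
$\cY^+$ has the expected dimension. By Serre duality, the space in (iii) is dual to
$H^0(\Gr^+,S^n(\RHom(\GG,E)^*))$. So (iii) is the case $b=0$ of Lemma 2. $\bullet$

\stmt{Lemma 6.} \quad $\Ext^1(\overline U,\LL)^{S_n}=0$.

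\pf Let ${\cal R}$ be the perfect complex on $\Gr^+$ obtained by pushing forward
$R{\cal H}om(\LL,(\nu\GG)^{\bx n})$ and taking $S_n$-invariants. By Serre duality its
fibre at $\xi$ is dual to $\RHom(\GG_\xi^{\bx n},\LL)^{S_n}$, and $R\Gamma({\cal R})$ is
dual to $\RHom(\overline U,\LL)^{S_n}$.

Each $\GG_\xi$ satisfies the hypothesis of Lemma 4. Indeed, the spaces
$\Hom(G_0,\GG_{\xi'})$ form a vector bundle as $\xi'$ varies, so the inclusion
$G_0\to\GG_\xi$ deforms to an injection $G_0\to E$. By Lemmas 4 and 5(ii), at a point of
codimension $j$ the complex ${\cal R}$ has a minimal free model in degrees $\ge-j$.
Suppose that ${\cal R}$ had cohomology in negative degrees, and localize at a generic point
of the support of that cohomology. The part of the minimal model in degrees $\le0$ then has
length at most the depth of the local ring, and its higher homology has finite length. By
the acyclicity lemma \cite{PSz} this homology is zero, a contradiction. Hence
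$H^{-1}(\Gr^+,{\cal R})=0$. $\bullet$

\medskip
We now prove $(**)$. Regard $s$ as an equivariant map $U^{\bx n}\to W^{\bx n}$. For
$x\in\cH$, the kernel of $\Hom(\zeta(M),x)$ is $\Hom(C,x)$. So, for any $\CC$ as in \S2.4
and any map $\widehat U\to I=\bigoplus I_{x_i}$, the induced linear map
$\HH\to\Hom_\Gamma(\widehat W,I)$ pulls $\JJ(\widehat W,I)$ back into $\JJ_\HH$. Maps
$\widehat U\to I_{x_i}$ are linear forms on $\Hom(U,x_i)$. Therefore $w\circ s=0$ for every
$w$ in the kernel of the map in (1). These $w$ are exactly the maps
$$
W^{\bx n}/\cA\to x_1\bx\cdots\bx x_n .
$$
Letting the $x_i$ run over all torsion sheaves, we conclude that $s$ takes values in $\cA$.

On the dual side, the indecomposables $x\in\CC^+$ have only scalar endomorphisms. So the
equations of Theorem 1.3 are the minors of $H^0(\psi\otimes x)$ whose size exceeds the rank
at $\zeta(M)$. This matrix is the transpose of $\Hom(\psi,\nu(x^\vee))$, and $\nu(x^\vee)$
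is a preinjective $A$-module. So these minors lie in $\JJ_\HH$. The same argument shows that
$s$ kills the kernel of $H^0(U^{\bx n}\otimes x^{\bx n})\to\VV^+(x,\dots,x)$ for
$x=T^\vee(l)$. By Lemma 5(i), $s$ factors through $\overline U$.

Thus $s\in\Hom(\overline U,\cA)^{S_n}$. By Lemma 6 it lifts to
$\langle\fB\rangle\otimes\Hom(\overline U,E^{\bx n})^{S_n}$. By Lemma 5(iii), it is a linear
combination of the maps $(\beta\alpha)^{\bx n}$. This proves $(**)$, and with it case (b) of
Theorem 2.2. $\bullet$

\subsection{Wild quivers}

It remains to prove the converse. We transport an example of Carlson, recorded in \cite{R}.
Let $\Lambda=\kk[x,y]/(x^2,y^2)$, with simple module $S$, and put
$L_\lambda=\Lambda/(x-\lambda y)$. There are exact sequences
$$
0\to\rad\Lambda\to\Lambda\oplus S^2\to\Lambda/\mathrm{soc}\,\Lambda\to0,
$$
$$
0\to L_\lambda\to\rad\Lambda\to S\to0,\qquad
0\to S\to\Lambda/\mathrm{soc}\,\Lambda\to L_\mu\to0 .
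$$
A connected quiver $Q$ without oriented cycles which is neither Dynkin nor Euclidean is
strictly wild \cite{SS}. So there is a fully faithful exact functor $\Psi$ from
$\Lambda$-modules to representations of $Q$, given by a bimodule which is free of finite rank
over $\Lambda$. Put $M=\Psi(\Lambda)$ and $N_{\lambda\mu}=\Psi(L_\lambda\oplus L_\mu)$. The
sequences give $\hom(N_{\lambda\mu},X)\ge\hom(M,X)$ for all $X$. So each $N_{\lambda\mu}$ is a
zero of $\JJ(M)$.

But $\dim\End M=4$, while $\dim\End N_{\lambda\mu}=6$ for $\lambda\ne\mu$. The orbits of the
$N_{\lambda\mu}$ form a two-parameter family, so their union has the same dimension as the
orbit of $M$, and is disjoint from it. Therefore it is not contained in $Z(M)$. The proof of
Theorem 2.2 is complete. $\bullet$
\\[1em]
{\bf Concluding remarks}
\\[.5em]
In characteristic zero, Theorem 2.2 characterizes the Dynkin and Euclidean quivers, among
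connected quivers without oriented cycles, as those for which $(*)$ generates the ideal of
every orbit closure.

We have not proved (b) in positive characteristic, beyond the representations covered by (a).
The proof in \S\S2.4--2.6 uses the exactness of taking $S_n$-invariants. We expect the
statement to remain true, with sheaves of Schur algebras on the symmetric powers of the curve
in place of equivariant sheaves.

\end{document}
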